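\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}

\title[The positive roots of $fg+1$]{Descartes' bound for the positive roots of $fg+1$ has the optimal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct real polynomials $f$ and $g$ with at most $t$ monomials each such that $fg+1$ has $t^{2-o(1)}$ positive roots. Hence the bound $t^2$ given by Descartes' rule of signs cannot be improved by any power of $t$. This determines the growth exponent in a problem attributed to Chattopadhyay.
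\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

How many positive roots a polynomial can have, in terms of the size of a formula that computes it, is a question shared by real algebraic geometry and complexity theory. By Descartes' rule of signs, a real polynomial with $t$ monomials has at most $t-1$ positive roots, so a product of two such polynomials has at most $2t-2$. This argument breaks down as soon as a constant is added to the product. In this paper we show that almost quadratically many roots can then appear.

We consider equations in one variable
\begin{equation}\label{eq:main}
f(x)\,g(x)+1=0,
\end{equation}
where $f,g\in\R[x]$ have at most $t$ monomials each, with no restriction on their degrees, and $fg+1$ is not the zero polynomial. Let $Z(t)$ be the largest possible number of distinct positive solutions. Expanding the product and applying Descartes' rule gives $Z(t)\le t^2$. The problem of finding the true order of $Z(t)$ is attributed to Chattopadhyay. It became known as the simplest test case for Koiran's real $\tau$-conjecture~\cite{Koiran}, see~\cite{KPT,KPTT,Runners}. It was considered possible that $Z(t)$ is linear, and no bound $O(t^{2-\eps})$ was known. For the analogous problem in two variables such a bound does exist: the Newton polygon of $fg+1$ has $O(t^{4/3})$ edges~\cite{KPTT}. Our main result, Theorem~\ref{thm:main}, is that
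\begin{equation}\label{eq:limit}
\lim_{t\to\infty}\frac{\log Z(t)}{\log t}=2 .
\end{equation}

The closest earlier work is Frijio's disproof of the $\tau$-conjectures~\cite{Frijio}. He writes the polynomial
\begin{equation}\label{eq:Theta}
\Theta_N(x)=\sum_{a=0}^{N-1}(-1)^a\,4^{-a^2}x^a,
\end{equation}
which has $N-1$ positive roots, as a sum of $N^{o(1)}$ products of $N^{o(1)}$ polynomials with $N^{o(1)}$ monomials. The roots come from cancellation between the many products, so this says nothing about~\eqref{eq:main}. Our first step follows his scheme: the edges of a tensor network are paired in a grid, the grid is collapsed to its rows or to its columns, and the square $a^2$ is computed by interpolation. Frijio traces these ideas to the preprints~\cite{SAT,Gerko,ATG}, which we know only through his account. We run the scheme with an identity of Hrube\v s~\cite{Hrubes} on sums of squares, and we prove in full the variant that we need.

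The new part of the paper is the passage from many products to one. When two sums are multiplied, the wanted products come with cross terms. We arrange that every cross term either involves fewer digits of the exponent than the polynomial we are trying to produce, or can be made negligible by a rescaling, as in the theory of border rank~\cite{Bini}. The surviving cross terms have the same kind of description as $\Theta_N$. They can therefore be cancelled in turn, until only a little more than half of the digits is involved.

In Section~\ref{sec:split} we recall Hrube\v s's identity and use it to split a large product of equalities into few pieces (Proposition~\ref{prop:wiring}). In Section~\ref{sec:simple} we introduce \emph{simple} polynomials (Definition~\ref{def:simple}), of which $\Theta_N$ is an instance by Example~\ref{ex:Theta}. Theorem~\ref{thm:decomp} decomposes a simple function along a random partition of its variables, with factors that are again simple.

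In Section~\ref{sec:product} we write a simple polynomial as a single product, up to cross terms in fewer variables (Proposition~\ref{prop:product}). The only outside result needed there, apart from standard probability, is the existence of good codes with linear size encoders. In Section~\ref{sec:roots} we iterate this step. Theorem~\ref{thm:square} approximates any simple polynomial by $H^2-K$ with $H$ and $K$ sparse, and \eqref{eq:limit} follows by checking signs at $N$ points.

\section{Splitting products of equalities}\label{sec:split}

We write $[n]=\{1,\dots,n\}$, and $\one(\cdot)$ for the indicator of a condition. This section is linear algebra, and its goal is Proposition~\ref{prop:wiring}.

\subsection{Two equalities}
Let $\Phi(\xi,\zeta,\xi',\zeta')$ be a real function of four variables with finite ranges. We denote by $\rk_1\Phi$ its rank as a matrix with rows $(\xi,\xi')$ and columns $(\zeta,\zeta')$. We denote by $\rk_2\Phi$ its rank as a matrix with rows $(\xi,\zeta')$ and columns $(\zeta,\xi')$. The following lemma is the construction of~\cite{Hrubes}, with a weaker exponent that allows a short proof.

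\begin{lemma}\label{lem:Hrubes}
If $\xi,\zeta,\xi',\zeta'$ range over $\{0,1\}^w$, then $\one(\xi=\zeta)\one(\xi'=\zeta')=\Phi_1+\Phi_2$ with $\rk_i\Phi_i\le 2^{11(w+1)/6}$ for $i=1,2$.
\end{lemma}

\begin{proof}
Put $h=w+1$. Take symmetric matrices $\gamma_1,\dots,\gamma_h$ of size $2^h$ which anticommute and have square $I$, for instance
\[
\gamma_i=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(i-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes I_2^{\otimes(h-i)}.
\]
Identify the range of $\xi,\zeta$ with the vectors of even weight in $\{0,1\}^h$, and the range of $\xi',\zeta'$ with some $2^w$ of the row indices of these matrices. Let $M_\xi=\gamma_1^{\xi_1}\cdots\gamma_h^{\xi_h}$, an orthogonal matrix. If $\xi$ and $\zeta$ are at Hamming distance $d=d(\xi,\zeta)$, then $M_\xi M_\zeta^T$ is, up to sign, a product of $d$ distinct $\gamma_i$. It is therefore antisymmetric when $d\equiv2 \pmod 4$. Set
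\[
P(\xi,\zeta)=\prod_{1\le l\le h/4}\Bigl(1-\frac{d(\xi,\zeta)}{4l}\Bigr),
\]
\[
\Phi_1=\tfrac12P(\xi,\zeta)\,(M_\xi M_\zeta^T)_{\xi'\zeta'},\qquad
\Phi_2=\tfrac12P(\xi,\zeta)\,(M_\xi M_\zeta^T)_{\zeta'\xi'}.
\]
The sum $\Phi_1+\Phi_2$ equals $\one(\xi'=\zeta')$ if $d=0$. It vanishes by antisymmetry if $d\equiv 2\pmod 4$, and it vanishes because $P$ does if $d$ is a positive multiple of $4$.

For fixed $\zeta$, the function $P$ is a polynomial of degree at most $h/4$ in the bits of $\xi$. So the matrix $P$ has rank at most $\sum_{i\le h/4}\binom hi\le 2^{5h/6}$. The other factor of $\Phi_i$ has $\rk_i\le 2^h$, and rank is submultiplicative under entrywise products.
\end{proof}

We will need equalities of different lengths. Put $\theta=\sqrt{133}/12$, so that $1/\sqrt2<\theta<1$.

\begin{lemma}\label{lem:two}
If $\xi,\zeta\in\{0,1\}^w$ and $\xi',\zeta'\in\{0,1\}^{w'}$, then $\one(\xi=\zeta)\one(\xi'=\zeta')$ is a sum of two functions. For each of them, say $\Phi$, there are integers $n_1,n_2\ge0$ with
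\[
\rk_1\Phi\le4^{n_1},\qquad \rk_2\Phi\le 4^{n_2},\qquad \sqrt{n_1^2+n_2^2}\le\theta\sqrt{w^2+w'^2}+3 .
\]
\end{lemma}

\begin{proof}
By symmetry we may assume $w\ge w'$. Apply Lemma~\ref{lem:Hrubes} to $\xi',\zeta'$ and the first $w'$ bits of $\xi,\zeta$, and multiply by the indicator that the remaining bits agree. Each summand has one rank at most $2^{w+5w'/6+11/6}$, and its other rank is trivially at most $2^{w+w'}$. So one $n_i$ can be taken at most $\frac12(w+\frac56w')+2$, and the other at most $\frac12(w+w')+1$. Finally, the Cauchy--Schwarz inequality gives
\[
(w+w')^2+(w+\tfrac56w')^2\le(3+\tfrac{25}{36})(w^2+w'^2)=4\theta^2(w^2+w'^2).\qedhere
\]
\end{proof}

\subsection{Wirings}
Fix integers $Q\ge2$ and $n\ge1$ and a finite set $I$. The elements of $V=[Q]^I$ are called \emph{sites} and those of $[n]$ are called \emph{layers}. An \emph{edge} is an element $e=(u,v,\lambda)$ of $\E=V\times V\times[n]$. A \emph{wiring} is a function $w$ from $\E$ to the nonnegative integers. It attaches to the edge $e$ two variables $\xi_e,\zeta_e\in\{0,1\}^{w(e)}$, called its \emph{ends}, which are located at $(u,\lambda)$ and $(v,\lambda)$ respectively. We put
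\[
\Delta_w=\prod_{e\in\E}\one(\xi_e=\zeta_e),\qquad
\|w\|=\Bigl(|\E|\sum_{e\in\E}w(e)^2\Bigr)^{1/2}\ \ge\ \sum_{e\in\E}w(e).
\]

\begin{definition}
A function of the ends is \emph{split along} $\kappa\in I$ if it is a product of functions indexed by $(c,\lambda)\in[Q]\times[n]$, where the factor $(c,\lambda)$ depends only on the ends located at pairs $(u,\lambda)$ with $u_\kappa=c$. It is \emph{split} if it is split along some $\kappa$.
\end{definition}

The next statement plays the role of the graph reduction in~\cite[Section~4]{Frijio}.

\begin{prop}\label{prop:wiring}
If $|I|=2^j$, then $\Delta_w$ is a sum of at most $2^{\theta^j\|w\|+c_jn}$ split functions, where $c_j$ depends only on $j$ and $Q$.
\end{prop}

\begin{proof}
For $j=0$, expand each equality as $\sum_\pi\one(\xi_e=\pi)\one(\zeta_e=\pi)$.

For $j>0$, divide $I$ into halves $I_1,I_2$, so that $V=V_1\times V_2$ with $V_i=[Q]^{I_i}$. Consider the involution of $\E$
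\[
e=\bigl((u_1,u_2),(v_1,v_2),\lambda\bigr)\longmapsto e'=\bigl((u_1,v_2),(v_1,u_2),\lambda\bigr).
\]
Apply Lemma~\ref{lem:two} to every orbit $\{e,e'\}$ with two elements. This writes $\Delta_w$ as a sum of at most $2^{|\E|}$ products. Fix one of them, $\Pi$.

On an orbit with two elements, put $w_i(e)=w_i(e')=n_i$, where $n_1,n_2$ belong to the chosen summand $\Phi$. A fixed edge has $u_2=v_2$, and there we put $w_1(e)=w(e)$ and $w_2(e)=0$. By Lemma~\ref{lem:two}, the inequality $\sqrt2\,\theta>1$ and Minkowski's inequality,
\[
\Bigl(\sum_e w_1(e)^2+\sum_e w_2(e)^2\Bigr)^{1/2}\le\sqrt2\,\theta\Bigl(\sum_e w(e)^2\Bigr)^{1/2}+3\sqrt{2|\E|}.
\]
Hence $\|w_i\|\le\theta\|w\|+3|\E|$ for some $i\in\{1,2\}$, which we now fix. Project the sites to $V_i$, and let $\bar w$ be the wiring on $V_i$ obtained by summing $w_i$ over the edges with a given projection. All the fibres have the same size, so $\|\bar w\|\le\|w_i\|$ by Cauchy--Schwarz.

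For an orbit with two elements, the bound on $\rk_i\Phi$ gives
\[
\Phi=\sum_{\pi\in\{0,1\}^{2n_i}}U_\pi U'_\pi,
\]
where $U_\pi$ depends on two ends lying over $u_i$ and $U'_\pi$ on two ends lying over $v_i$. The projections of $e$ and $e'$ both join $u_i$ to $v_i$, in one direction or the other, and each of them can carry $n_i$ bits of $\pi$. A fixed edge is kept as it is if $i=1$. If $i=2$, both its ends lie over the same site and it needs no bits. Thus
\[
\Pi=\sum_{\text{ends of }\bar w}\Delta_{\bar w}\prod_{(\bar u,\lambda)\in V_i\times[n]}\Psi_{\bar u,\lambda},
\]
where $\Psi_{\bar u,\lambda}$ depends only on the ends of $w$ and $\bar w$ in layer $\lambda$ which lie over $\bar u$.

Now expand $\Delta_{\bar w}$ by induction. If it is replaced by a function split along $\kappa\in I_i$, the sum above factors over the pairs $(c,\lambda)$, and the result is split along $\kappa$. The total number of summands is at most $2^{\theta^j\|w\|+4|\E|+c_{j-1}n}$, and $|\E|=nQ^{2^{j+1}}$.
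\end{proof}

\section{Simple polynomials and their decompositions}\label{sec:simple}

From now on $r$ is a large integer. A \emph{constant} may depend on the parameters fixed before it, but never on $r$, and the same holds for the symbol $O(\cdot)$. We define a class of polynomials in $r$ variables which is stable under all the operations used later, and we prove Theorem~\ref{thm:decomp} for it.

\subsection{Definition and first properties}

\begin{definition}\label{def:simple}
Let $C\ge2$ be an integer, and consider variables with ranges of the form $\{0,\dots,d\}$, $d<C$. A \emph{table} is any real function of at most $C$ variables. A \emph{Gaussian} is a function $\exp(\alpha z^2)$, where $\alpha\in\R$ and $z=\sum_i2^iz_i$ for a list $z_0,z_1,\dots$ of at most $Cr$ variables with values in $\{0,1\}$. A function $F$ is \emph{$C$-simple} if
\[
F(a)=\sum_y\prod_\nu\phi_\nu(a,y),
\]
where $(a,y)$ consists of at most $Cr$ variables, and the factors $\phi_\nu$ are at most $Cr$ tables and at most $C$ Gaussians. The variables $y$ are called \emph{hidden}.

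A polynomial $T\in\R[x_1,\dots,x_r]$ is \emph{$C$-simple} if $T=\sum_aF(a)\,x_1^{a_1}\cdots x_r^{a_r}$ for a $C$-simple function $F$. We say \emph{simple} for $C$-simple with $C$ a constant.
\end{definition}

No bound is imposed on the values of the tables. We write $\deg_lT$ for the degree of $T$ in $x_l$. By restricting ranges, we may always assume that $a_l$ runs from $0$ to $\deg_lT$.

\begin{lemma}\label{lem:closure}
The following operations preserve simplicity, and the new constant depends only on the constants in the hypotheses.
\begin{enumerate}
\item Multiplying a function by a scalar, multiplying two functions, and fixing or summing over any set of variables.
\item Composing a function with a map which is computed, on binary expansions, by a Boolean circuit of size $O(r)$.
\item Passing from a function $F(y)$ to the polynomial $\sum_yF(y)\prod_lx_l^{e_l(y)}$, where each $e_l$ is a nonnegative integer of size $O(1)$ depending on $O(1)$ variables.
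\end{enumerate}
In particular, the product of two simple polynomials is simple.
\end{lemma}

\begin{proof}
For (1), concatenate the lists of factors, add indicator tables, or declare variables hidden. For (2), add a hidden variable for each gate and a table which checks its value, and tie the inputs and outputs to their binary digits by tables. For (3), multiply by the tables $\one(a_l=e_l(y))$ and sum over $y$. The last assertion follows from (1) and (3).
\end{proof}

\begin{example}\label{ex:Theta}
Let $b\geq 2$ be a fixed power of $2$ and $N=b^r$. For $a\in\{0,\dots,b-1\}^r$ put $\tilde a=\sum_la_lb^{l-1}$, and let
\[
T_N=\sum_a(-1)^{a_1}4^{-\tilde a^2}\,x_1^{a_1}\cdots x_r^{a_r}.
\]
Taking the bits of $\tilde a$ as hidden variables, we see that $T_N$ is simple, with one Gaussian. The substitution $x_l=x^{b^{l-1}}$ turns $T_N$ into the polynomial $\Theta_N$ of~\eqref{eq:Theta}. For $0\le j<N$ we have
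\begin{equation}\label{eq:signs}
\bigl|(-1)^j4^{-j^2}\Theta_N(16^j)-1\bigr|\le2\sum_{d\ge1}4^{-d^2}<\tfrac23 .
\end{equation}
So $\Theta_N$ alternates in sign at the points $1,16,\dots,16^{N-1}$.
\end{example}

\subsection{Decomposition along random labels}

\begin{thm}\label{thm:decomp}
Given $C$, $Q\ge2$ and $\eta>0$, there are constants $\ell$ and $C'$ such that the following holds for all large $r$. Let $F$ be a $C$-simple function, and give its variables independent uniform labels in $[Q]^\ell$. With probability at least $1/2$, we can write
\[
F=\sum_{i=1}^k\ \prod_{c=1}^QF_{i,c},\qquad k\le2^{\eta r},
\]
with indices $\kappa_1,\dots,\kappa_k\in[\ell]$ such that $F_{i,c}$ is $C'$-simple and depends only on the variables whose label has $\kappa_i$-th coordinate equal to $c$.
\end{thm}

\begin{proof}
Replace each variable by a chain of copies linked by equality tables. After increasing $C$, we may then assume that each variable occurs at most three times as an argument of a factor. Choose $j$ with $8C^2\theta^j\le\eta/2$. Put $\ell=2^j$, $V=[Q]^\ell$ and $q=|V|$, and number the sites from $0$ to $q-1$. Give independent uniform labels to the hidden variables and to the tables as well. We think of each variable and table as held by the site that labels it, and we describe messages which allow the sites to evaluate all the factors.

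For each occurrence of a variable in a table, the holder of the variable sends its value, in at most $C$ bits, to the holder of the table.

For a Gaussian $\exp(\alpha z^2)$ we use Toom--Cook interpolation, as in~\cite[Section~2]{Frijio}. Put $h=\lceil Cr/q^2\rceil$ and $\Omega=2^h$, and write $z=\sum_{u,i=0}^{q-1}z_{ui}\,\Omega^{u+qi}$ with $0\le z_{ui}<\Omega$. Define
\[
\psi_u(X)=\sum_iz_{ui}X^i,\qquad \psi(X)=\sum_u\Omega^u\psi_u(X).
\]
The bits of the numbers $z_{ui}$ are sent by their holders to site $u$. Site $u$ then sends $\psi_u(v)$ and $\psi_u(v+q)$ to each site $v$, using $h+O(1)$ bits for each value. Site $v$ can now compute $\psi(v)$ and $\psi(v+q)$. Since $z=\psi(\Omega^q)$ and $\deg\psi^2<2q$, Lagrange's formula gives
\[
z^2=\sum_{v=0}^{2q-1}\alpha_v\,\psi(v)^2,
\]
with numbers $\alpha_v$ independent of $z$. The Gaussian is thus a product of $2q$ Gaussians, two at each site. These computations use $O(1)$ additions, shifts and multiplications by constants, so they have circuits of size $O(r)$.

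Fix an ordered pair of sites $(u,v)$, possibly equal. The expected number of bits sent from $u$ to $v$ is at most $3C^2r/q^2$ for the tables, and at most $3h+O(1)$ for each Gaussian. The total is at most $6C^2r/q^2+O(1)$. There are $O(r)$ labels, and changing one of them changes this number of bits by $O(1)$, so its variance is $O(r)$. By Chebyshev's inequality, with probability tending to $1$, at most $7C^2r/q^2$ bits are sent along every ordered pair. In particular, with probability at least $1/2$ the labels of the variables of $F$ extend to such a choice of all labels. Fix one.

Let $w_0$ be a constant so large that $n=\lceil7C^2r/(q^2w_0)\rceil$ satisfies $c_jn\le\eta r/2$ for large $r$. Let $w$ be the wiring on $V$ with $n$ layers which is identically equal to $w_0$. Then $\|w\|=nq^2w_0\le8C^2r$ for large $r$. Padding the messages with zeros and placing them on the edges, we obtain
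\begin{equation}\label{eq:sites}
F=\sum_{\text{ends}}\Delta_w\prod_{u\in V}F_u .
\end{equation}
Here $F_u$ depends on the variables of $F$ held by $u$ and on the ends located at $u$. It is the sum, over the hidden variables held by $u$, of the product of the factors evaluated at $u$ and of the indicator that the outgoing messages are correct. We set it to zero if an incoming message encodes no admissible value. By Lemma~\ref{lem:closure}, $F_u$ is simple.

By Proposition~\ref{prop:wiring}, $\Delta_w$ is a sum of at most $2^{\eta r}$ split functions. Substituting into~\eqref{eq:sites} one which is split along $\kappa$ gives a product of $Q$ functions. The $c$-th of them is the sum, over the ends at the sites with $u_\kappa=c$, of the product of the corresponding $F_u$ and of the $n$ factors indexed by $(c,\lambda)$. Each of these $n$ factors depends on at most $2q^2$ ends of $w_0$ bits, so it is a table. Lemma~\ref{lem:closure} now shows that all $Q$ functions are simple.
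\end{proof}

\section{From a sum of products to one product}\label{sec:product}

In this section we merge the summands of Theorem~\ref{thm:decomp} into a single product and control the cross terms. The outcome is Proposition~\ref{prop:product}. The following example shows the first of the two devices involved.

\begin{example}\label{ex:cross}
Suppose that we want to produce $x_1^{\beta_1}x_2^{\beta_2}(A_1B_1+A_2B_2)$, where the $A_i$ and $B_i$ do not involve $x_1,x_2$. The product
\[
\bigl(x_1^{\beta_1}A_1+x_2^{\beta_2}A_2\bigr)\bigl(x_2^{\beta_2}B_1+x_1^{\beta_1}B_2\bigr)
\]
does this, with cross terms $x_1^{2\beta_1}A_1B_2$ and $x_2^{2\beta_2}A_2B_1$. The first is free of $x_2$ and the second is free of $x_1$. This remains true after summing over all $(\beta_1,\beta_2)$.
\end{example}

The second device handles cross terms between different values of $\beta$. We let the partition of the remaining variables depend on $\beta$ through an error-correcting code.

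\begin{thm}[\cite{Spielman}]\label{thm:code}
There is an absolute constant $0<\gamma\le1$ such that, for all large $n$, some map $\{0,1\}^{\lfloor\gamma n\rfloor}\to\{0,1\}^n$ is computed by a Boolean circuit of size $O(n)$ and sends distinct words to words at Hamming distance at least $\gamma n$.
\end{thm}

The codes of~\cite{Spielman} have lengths in a geometric progression, and the other lengths are obtained by padding. For the rest of the paper we fix rational numbers $\eps,\sigma,\delta$ with
\begin{equation}\label{eq:constants}
0<\eps\le\tfrac1{10},\qquad \sigma=\tfrac12+\eps,\qquad 0<5\delta\le\min\{2\eps^2,\ \eps\gamma/4\}.
\end{equation}
We identify a set of variables $x_l$ with the set of their indices.

\begin{prop}\label{prop:product}
Fix $C$, a power of two $D\ge2$, a rational number $s$ with $\sigma+\eps<s\le1$, and $\mu,\eta>0$ with $\mu\log_2D\le\delta^2$ and $\eta\le\mu/400$. There is a constant $C'$ such that the following holds for all large $r$, with $m=\lfloor\mu r\rfloor$.

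Let $W\subset E\subset[r]$ with $|W|=m$ and $|E|=\lfloor sr\rfloor$. Let $T$ be a $C$-simple polynomial in the variables $E$, with $\deg_lT<D$ for all $l$. Let $\Y$ be a family of at most $2^{\delta^2r}$ subsets of $[r]$, each of size at most $(\sigma+2\delta)r$. Then there are polynomials $A$ and $B$, each a sum of at most $2^{\eta r}D^m$ summands which are $C'$-simple, such that:
\begin{enumerate}
\item Each summand involves at most $(\sigma+2\delta)r$ variables, and its degree in each $x_l$ is at most $\deg_lT$.
\item The variables of a summand of $A$, together with those of any summand of $A$ or with any $Y\in\Y$, number at most $(s-\delta)r$.
\item The difference $AB-T$ is the sum of
\begin{enumerate}
\item some of the products of a summand of $A$ and a summand of $B$, each involving at most $(s-\delta)r$ variables, and
\item at most $2^{2\eta r}$ polynomials $T'$ which are $C'$-simple, called \emph{residues}. Each is free of at least $m/5$ variables of $W$, and satisfies $\deg_lT'\le\deg_lT$ for $l\notin W$ and $\deg_lT'\le2\deg_lT$ for $l\in W$.
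\end{enumerate}
\end{enumerate}
\end{prop}

\begin{proof}
Put $p=1-\sigma/s$, so that $\eps<p<1/2$, and let $Q$ be the denominator of $p$. Put $E'=E\setminus W$. Note that $m\le\delta r$, and that $|E'|\ge r/2$ for large $r$. Write
\[
T=\sum_{\beta,a}F(\beta,a)\,x^\beta x^a,
\]
where $\beta$ collects the exponents of the variables in $W$ and $a$ those of the variables in $E'$. There are at most $D^m\le2^{\delta^2r}$ values of $\beta$, and $\delta^2r\le\gamma|E'|$. So Theorem~\ref{thm:code} provides a map $\beta\mapsto\chi(\beta)\in\{0,1\}^{E'}$, with a circuit of size $O(r)$, whose values at distinct $\beta$ differ in at least $\gamma|E'|$ places.

\emph{The partitions.} For $l\in E'$ introduce two variables $y_{l,0},y_{l,1}$ with the same range as $a_l$. The function
\[
\tilde F(\beta,y)=F\bigl(\beta,(y_{l,\chi_l(\beta)})_{l\in E'}\bigr)
\]
is simple by Lemma~\ref{lem:closure}. Let $\ell$ be given by Theorem~\ref{thm:decomp} for $\tilde F$, $Q$ and $\eta$, and label the variables of $\tilde F$ at random. For each $\beta$ and each $\kappa\in[\ell]$ put
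\[
S(\beta,\kappa)=\{l\in E':\text{ the label of }y_{l,\chi_l(\beta)}\text{ has }\kappa\text{-th coordinate at most }pQ\}.
\]
Each $l\in E'$ belongs to this set with probability $p$, and the labels attached to different $l$ are independent. Suppose that $(\beta,\kappa)\ne(\beta',\kappa')$. Then the events $l\in S(\beta,\kappa)$ and $l\in S(\beta',\kappa')$ are independent for at least $\gamma|E'|$ indices $l$, because they concern different coordinates or different labels. Hence the expected size of $S(\beta',\kappa')\setminus S(\beta,\kappa)$ is at least $p(1-p)\gamma|E'|\ge\eps\gamma r/4\ge5\delta r$.

By Hoeffding's inequality, a sum of at most $r$ independent indicators deviates from its mean by more than $\delta r$ with probability at most $2e^{-2\delta^2r}$. We apply this to at most $3\ell^22^{2\delta^2r}$ sums. With probability tending to $1$, we get
\begin{gather}
\bigl|\,|S(\beta,\kappa)|-p|E'|\,\bigr|\le\delta r,\label{eq:size}\\
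|S(\beta,\kappa)\setminus Y|\le p(r-|Y|)+\delta r,\label{eq:old}\\
|S(\beta',\kappa')\setminus S(\beta,\kappa)|\ge\delta r,\label{eq:apart}
\end{gather}
for all $(\beta,\kappa)$, all $Y\in\Y$ and all $(\beta',\kappa')\ne(\beta,\kappa)$. We fix labels for which these inequalities and the conclusion of Theorem~\ref{thm:decomp} all hold.

In each summand of the decomposition of $\tilde F$, multiply together the factors with $c\le pQ$, and separately those with $c>pQ$. Then substitute $y_{l,\chi_l(\beta)}=a_l$ and $y_{l,1-\chi_l(\beta)}=0$. We obtain
\begin{equation}\label{eq:FAB}
F(\beta,a)=\sum_{i=1}^kG_i(\beta,a)\,G'_i(\beta,a),\qquad k\le2^{\eta r},
\end{equation}
where $G_i$ and $G'_i$ are simple functions of $(\beta,a)$. For fixed $\beta$, the function $G_i$ depends only on the $a_l$ with $l\in S(\beta,\kappa_i)$, and $G_i'$ only on the other $a_l$.

\emph{The product.} Choose subsets $R_1,\dots,R_k$ of $W$ with $|R_j\setminus R_i|\ge m/5$ for all $i\ne j$. For uniform random subsets this fails with probability at most $k^2e^{-m/200}$, which is less than $1$ for large $r$ since $\eta\le\mu/400$. With $S=S(\beta,\kappa_i)$, define
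\begin{align*}
A_{\beta,i}&=\prod_{l\in R_i}x_l^{\beta_l}\ \sum_{(a_l)_{l\in S}}G_i(\beta,a)\prod_{l\in S}x_l^{a_l},\\
B_{\beta,i}&=\prod_{l\in W\setminus R_i}x_l^{\beta_l}\ \sum_{(a_l)_{l\in E'\setminus S}}G'_i(\beta,a)\prod_{l\in E'\setminus S}x_l^{a_l},
\end{align*}
and let $A=\sum_{\beta,i}A_{\beta,i}$ and $B=\sum_{\beta,i}B_{\beta,i}$. The summands are simple by Lemma~\ref{lem:closure}, and they satisfy the degree bound in (1).

The variables of $A_{\beta,i}$ lie in $W\cup S$ and those of $B_{\beta,i}$ lie in $E\setminus S$. Since $ps=s-\sigma$, inequality~\eqref{eq:size} gives
\[
|W\cup S|\le(s-\sigma+2\delta)r,\qquad |E\setminus S|\le(\sigma+2\delta)r .
\]
As $s-\sigma\le\sigma$, this proves (1).

Two summands of $A$ involve together at most $(2s-2\sigma+4\delta)r\le(s-2\eps+4\delta)r$ variables. For $Y\in\Y$, inequality~\eqref{eq:old} gives
\begin{align*}
|W\cup S\cup Y|&\le pr+(1-p)|Y|+2\delta r\le\bigl(\sigma+p(1-\sigma)+4\delta\bigr)r\\
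&=\bigl(s-p(s+\sigma-1)+4\delta\bigr)r\le(s-2\eps^2+4\delta)r.
\end{align*}
Both bounds are at most $(s-\delta)r$ by~\eqref{eq:constants}, which proves (2).

It remains to expand $AB$. If $(\beta,\kappa_i)\ne(\beta',\kappa_j)$, the product $A_{\beta,i}B_{\beta',j}$ is free of the variables in $S(\beta',\kappa_j)\setminus S(\beta,\kappa_i)$. By~\eqref{eq:apart} it is of type (a). We collect the other products, for each pair $(i,j)$ with $\kappa_i=\kappa_j$, into
\[
T_{ij}=\sum_\beta A_{\beta,i}B_{\beta,j}
=\sum_{\beta,a}G_i(\beta,a)\,G'_j(\beta,a)\ x^a\prod_{l\in R_i}x_l^{\beta_l}\prod_{l\in W\setminus R_j}x_l^{\beta_l}.
\]
By~\eqref{eq:FAB} we have $\sum_iT_{ii}=T$. For $i\ne j$, the last expression shows that $T_{ij}$ is simple, that it is free of the variables in $R_j\setminus R_i$, and that its degrees are as stated in (b). These $T_{ij}$ are the residues.
\end{proof}

\begin{remark}
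Each residue is a sum of exponentially many products, and yet it is one simple polynomial. This is why we needed simple factors in Theorem~\ref{thm:decomp} and a code with a small circuit. It lets us apply the proposition to the residues again without losing control of their number.
\end{remark}

\section{Almost quadratically many positive roots}\label{sec:roots}

We keep the constants of~\eqref{eq:constants}. Put $s_j=1-j\delta$, and let $J$ be the first index with $s_J\le\sigma+\eps$. Note that $J$ depends only on $\eps$ and $\delta$. We denote by $\|\cdot\|_1$ the sum of the absolute values of the coefficients of a polynomial.

\subsection{A square minus a sparse polynomial}

\begin{thm}\label{thm:square}
Fix $C$ and a power of two $b\geq2$, and put $D=4^Jb$. The following holds for all large $r$. Let $T$ be a $C$-simple polynomial with $\deg_lT<b$ for all $l$, and let $\tau>0$. Then there are $H,K\in\R[x_1,\dots,x_r]$, of degree less than $D$ in each variable and with at most $2^rD^{(1/2+2\eps)r}$ monomials each, such that
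\[
\|H^2-K-T\|_1<\tau .
\]
\end{thm}

\begin{proof}
Choose constants $\mu$, $L$ and $\eta$, in this order, with $\mu,\eta>0$ and
\[
2^{J+2}\mu\log_2D\le\delta^2,\qquad L=\lceil6\delta/\mu\rceil,\qquad \eta\le\mu/400,\qquad (2L+1)\eta<\mu .
\]
For large $r$, the number $m=\lfloor\mu r\rfloor$ satisfies $5\delta r\le Lm\le r/2$. Put $n_0=1$ and $n_{j+1}=n_j^2D^{4\mu r}$. Then $n_j=D^{4(2^j-1)\mu r}\le2^{\delta^2r}$ for $j\le J$.

We maintain a list of polynomials called \emph{terms}, with sum $H$, and a list of polynomials called \emph{pieces}, with sum $K$, in such a way that $\|H^2-K-T\|_1<\tau$. Initially there are no terms and the only piece is $-T$. We proceed in rounds $j=0,\dots,J-1$. Before round $j$, and at the end for $j=J$, the following will hold:
\begin{enumerate}
\item[(i)] there are at most $n_j$ terms and at most $n_j$ pieces;
\item[(ii)] each term involves at most $(\sigma+2\delta)r$ variables, and each piece at most $s_jr$;
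\item[(iii)] all terms and pieces are simple, of degree less than $4^jb$ in each variable.
\end{enumerate}

\emph{Cancelling one piece.} Let $U$ be a nonzero piece in round $j$, and let $W\subset E$ be sets as in Proposition~\ref{prop:product} for $s=s_j$, with $E$ containing the variables of $U$. Apply the proposition to $-U/2$, taking for $\Y$ the sets of variables of the current terms. For $\Lambda>0$ we have
\begin{align*}
(H+\Lambda A+\Lambda^{-1}B)^2={}&H^2+2AB+\Lambda^2A^2+2\Lambda AH\\
&+\bigl(2\Lambda^{-1}BH+\Lambda^{-2}B^2\bigr).
\end{align*}
The last bracket tends to zero as $\Lambda\to\infty$. We fix $\Lambda$ so large that adding this bracket to $H^2-K-T$ leaves its norm below $\tau$.

We add the summands of $\Lambda A$ and $\Lambda^{-1}B$ to the list of terms, and we replace $K$ by $K+2AB+\Lambda^2A^2+2\Lambda AH$. By Proposition~\ref{prop:product}(3), this removes $U$ from the list of pieces and creates new pieces of two kinds. The first kind consists of the residues, multiplied by $2$. The second kind consists of scalar multiples of products of two terms, at least one of which is new. By parts (2) and (3a) of the proposition, a piece of the second kind involves at most $(s_j-\delta)r=s_{j+1}r$ variables.

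\emph{One round.} For each piece $U$ present at the start of round $j$, choose a set $E$ of size $\lfloor s_jr\rfloor$ containing its variables, and disjoint subsets $W_1,\dots,W_L$ of $E$ of size $m$. Cancel $U$ using $W_1$. Then cancel its residues, one after the other, using $W_2$, then their residues using $W_3$, and so on up to $W_L$. Zero pieces are discarded. Pieces of the second kind are left for the next round, and so are the residues of the $L$-th generation.

The sets $W_i$ are disjoint, so a variable lost in one generation does not return in a later one. Hence a residue of the $L$-th generation involves at most $s_jr-Lm/5\le s_{j+1}r$ variables. Together with Proposition~\ref{prop:product}(1), this gives (ii).

For the same reason, each degree is doubled at most once along a chain of residues. So all residues and terms have degree less than $2\cdot4^jb\le D$ in each variable, and products of two terms have degree less than $4^{j+1}b$. Every polynomial created in the round is obtained from those present at its start by at most $L$ successive applications of Proposition~\ref{prop:product}, scalar multiplications, and at most one product of two terms. This gives (iii), with a constant independent of $r$ and of $\Lambda$.

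Each initial piece has at most $(L+1)2^{2L\eta r}$ descendants, counting itself and its residues of all generations. Each cancellation adds at most $2^{\eta r+1}D^m$ terms. Since $(2L+1)\eta<\mu$, for large $r$ the number of terms and the number of residues both stay below $\frac12n_jD^{2\mu r}$. In particular, $\Y$ always has at most $2^{\delta^2r}$ members, as the proposition requires. An ordered pair of terms gives at most one piece of the second kind. So the round ends with at most $n_j^2D^{4\mu r}=n_{j+1}$ pieces, which gives (i).

\emph{Conclusion.} Only finitely many constants occur in the $J$ rounds, so one lower bound on $r$ serves for all the steps. At the end, $H$ and $K$ are sums of at most $2^{\delta^2r}$ polynomials. Each of these involves at most $(\sigma+\eps)r=(\frac12+2\eps)r$ variables and has degree less than $D$ in each of them. This gives the bound on the number of monomials.
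\end{proof}

\subsection{The equation $fg+1=0$}
We can now prove~\eqref{eq:limit}.

\begin{thm}\label{thm:main}
For every $\eps'>0$ and every sufficiently large $t$, there are $f,g\in\Q[x]$ with at most $t$ monomials each such that $fg+1$ is not zero and has at least $t^{2-\eps'}$ distinct positive roots. Consequently $Z(t)=t^{2-o(1)}$.
\end{thm}

\begin{proof}
Choose $\eps$ in~\eqref{eq:constants} with $2/(1+6\eps)>2-\eps'$, and then a power of two $b$ with $b^\eps\ge2\cdot4^J$. For $N=b^r$ and $D=4^Jb$ we have
\[
2^rD^{(1/2+2\eps)r}\le(2\cdot4^J)^rN^{1/2+2\eps}\le N^{1/2+3\eps}.
\]
Apply Theorem~\ref{thm:square} to the polynomial $T_N$ of Example~\ref{ex:Theta}, and substitute $x_l=x^{b^{l-1}}$. We get $H,K\in\R[x]$ with at most $N^{1/2+3\eps}$ monomials each and with $\|H^2-K-\Theta_N\|_1<\tau$. Their degrees are bounded independently of $\tau$. So by~\eqref{eq:signs}, for $\tau$ small enough, $H^2-K$ has sign $(-1)^j$ at $16^j$ for $j=0,\dots,N-1$.

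For $\lambda>0$ put
\[
f=1+\lambda H+\lambda^2K,\qquad g=\lambda H-1 .
\]
Then
\[
fg+1=\lambda^2\,(H^2-K+\lambda HK).
\]
For small $\lambda$, this polynomial has the same signs as $H^2-K$ at the $N$ points $16^j$. These strict sign conditions survive a small perturbation of the nonzero coefficients of $f$ and $g$, which we may thus take rational. By the intermediate value theorem, $fg+1$ has at least $N-1$ positive roots. Moreover, $f$ and $g$ have at most $3N^{1/2+3\eps}$ monomials.

Given a large $t$, take the largest $r$ with $3N^{1/2+3\eps}\le t$. Then $N>b^{-1}(t/3)^{2/(1+6\eps)}$, so $N-1\ge t^{2-\eps'}$ when $t$ is large enough. The upper bound $Z(t)\le t^2$ is Descartes' rule.
\end{proof}

The same examples show that two other quadratic bounds given by Descartes' rule have the right exponent.

\begin{cor}\label{cor:more}
\begin{enumerate}
\item A nonconstant product of two real polynomials with at most $t$ monomials each can have $t^{2-o(1)}$ positive critical points.
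\item A nonzero polynomial $h_1^2-h_2^2+1$, where $h_1$ and $h_2$ have at most $t$ monomials each, can have $t^{2-o(1)}$ positive roots.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), apply Rolle's theorem to $fg+1$. For (2), take $h_1=(f+g)/2$ and $h_2=(f-g)/2$, with $f$ and $g$ given by Theorem~\ref{thm:main} for $\lfloor t/2\rfloor$.
\end{proof}

\begin{remark}
Our argument determines the exponent of $Z(t)$, but it does not decide whether $Z(t)=o(t^2)$. It also gives no lower bound for Newton polygons, because it relies on cancellation between arbitrary real coefficients. By the bound $O(t^{4/3})$ of~\cite{KPTT}, the real roots of $fg+1$ and the edges of its bivariate analogue have different growth exponents.
\end{remark}

\end{document}
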